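\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gp}[3]{({#1}\,|\,{#2})_{#3}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inter}{\operatorname{int}}

\title{Differentiable actions of hyperbolic groups on spheres}
\author{Claude}
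\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every hyperbolic group $G$ and every finite $r$, we construct a faithful action of $G$ on a sphere by $C^r$ diffeomorphisms. The action has the dynamics of a convex cocompact Kleinian group: it is expanding along a copy of $\partial G$, and proper and cocompact elsewhere. In particular, random groups at any density below $1/2$ act faithfully by $C^r$ diffeomorphisms on closed manifolds.
\end{abstract}

\maketitle

\section{Introduction}

A convex cocompact group of isometries of $\mathbb{H}^{n+1}$ acts by diffeomorphisms on the sphere at infinity. Its Gromov boundary appears there as the limit set, along which the action is expanding, and Sullivan \cite{Sullivan} used this expansion to prove structural stability. An abstract hyperbolic group has the same topological dynamics on its boundary, but comes with no manifold on which to take derivatives. Even when the boundary is a sphere there is in general no natural $C^1$ structure, which is why the stability theorem of Mann and Manning \cite{MM} is a statement about homeomorphisms. We show that the missing differentiable structure can always be supplied, to any finite order, by placing the boundary in a sphere of large dimension.

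Let $\ball^{n+1}$ be the closed ball, with boundary $S^n$. We call an action of a hyperbolic group $G$ on $\ball^{n+1}$ by $C^1$ diffeomorphisms \emph{convex cocompact} if there is a compact invariant set $\Lambda\subset S^n$ with the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The action is a convergence action with limit set $\Lambda$, and $\Lambda$ is equivariantly homeomorphic to $\partial G$.
\item\label{C2} The action on $\ball^{n+1}-\Lambda$ is properly discontinuous and cocompact.
\item\label{C3} For each $\lambda\in\Lambda$ there is $g\in G$ with $\|Dg(v)\|\ge 2\|v\|$ for all $v\in T_\lambda S^n$.
\end{enumerate}

\begin{theorem}[Differentiable realization]\label{thm:main}
Let $G$ be a hyperbolic group and let $r\ge1$ be an integer. For some $n$ there is a convex cocompact action of $G$ on $\ball^{n+1}$ by $C^r$ diffeomorphisms which is faithful on $S^n$. The action is $C^\infty$ away from the limit set.
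\end{theorem}

The group may have torsion, and it need not be linear or residually finite. Thus Theorem~\ref{thm:main} applies to groups which were not expected to act differentiably at all. Gromov conjectured that random groups have essentially no smooth actions on compact manifolds; see \cite{Fisher,FS}. For the density model, this fails in every finite regularity.

\begin{corollary}\label{cor:main}
Let $r\ge 1$ be an integer.
\begin{enumerate}
\item With overwhelming probability, a random group at density less than $1/2$ is infinite and acts faithfully on some sphere by $C^r$ diffeomorphisms.
\item There is an infinite, finitely presented group of $C^r$ diffeomorphisms of a sphere which has property (T), and all of whose finite-dimensional linear representations have finite image.
\end{enumerate}
\end{corollary}

Indeed, the groups in (1) are infinite and hyperbolic \cite{Gromov,Ollivier}, and M.~Kapovich \cite[\S8]{Kapovich} found hyperbolic quotients of quaternionic lattices with the properties in (2).

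\subsection*{History and related results}
Topological stability of boundary actions was proved by Bowden and Mann \cite{BM} for closed negatively curved manifolds, by Mann and Manning \cite{MM} for sphere boundaries, and by Mann, Manning and Weisman \cite{MMW} in general; see also \cite{Kim}. Kapovich, Kim and Lee \cite{KKL} extended Sullivan's argument to expanding actions on metric spaces. These works show how to do without derivatives. Theorem~\ref{thm:main} goes in the other direction: every boundary action is the restriction of a differentiable action satisfying Sullivan's expansion condition \ref{C3}.

The usual source of such actions is linear. An Anosov representation realizes $\partial G$ as an invariant subset of a flag manifold \cite{GW}, and all cubulated hyperbolic groups have Anosov representations \cite{DFWZ}. This cannot work for the groups of \cite{Kapovich}, or for the non-residually finite hyperbolic group announced in \cite{OpenAI}. For general torsion-free hyperbolic groups, Farrell and Lafont \cite{FL}, building on Bestvina and Mess \cite{BeMe}, constructed actions by \emph{homeomorphisms} on closed balls which are proper and cocompact off a subset of the boundary. Theirs is the closest earlier result. As far as we know, even the existence of a faithful $C^1$ action on some closed manifold is new.

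On the metric side, Bonk and Schramm \cite{BS} used Assouad's snowflake embeddings \cite{Assouad} to embed every hyperbolic group quasi-isometrically, but not equivariantly, in some $\mathbb H^{n+1}$. Our limit sets should be thought of as snowflaked copies of $\partial G$, and it is the snowflaking that pays for the regularity. Two other ideas are borrowed. The use of blurred geodesics which converge exponentially comes from Mineyev \cite{Mineyev}. Obtaining a differentiable map as a limit $\lim\varphi_t\circ g\circ\varphi_{-t}$ is the method of wave operators, as in Nelson's account of Sternberg linearization \cite{Nelson}.

\subsection*{Scope}
The dimension $n$ depends on both $G$ and $r$, and in our construction it grows with $r$. We do not obtain $C^\infty$ actions, and we do not know whether they always exist. Nor do we address actions of random groups on a manifold fixed in advance, or volume preserving actions, which are the subject of \cite{FS}. When $\partial G$ is itself a sphere, we do not claim that the action on $\partial G$ is smoothable, since $\Lambda$ need not be a differentiable submanifold of $S^n$.

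\subsection*{Outline}
We build a manifold $Y$ with a smooth proper action of $G$, and an equivariant family of vector fields $V_o$, $o\in G$, each with a globally attracting zero. The orbits of $V_1$ are parameterized by a sphere, which we attach to $Y$ at infinity. At distance $\rho$ from the identity, the fields $V_1$ and $V_g$ differ by about $e^{-\rho}$. The action therefore extends differentiably to the sphere provided that orbits travel through $G$ very fast, at a speed $L$, while the derivative of the flow grows at an exponential rate which does not depend on $L$.

The model for $V_o$ is the equation $\dot\mu=-\mu+\nu$ for a probability measure $\mu$ on $G$. Old mass decays at rate $1$, while new mass $\nu$ is deposited about $L$ units ahead of the center of $\mu$, on the way to $o$. A separate clock prescribes the distance from $\nu$ to $o$. Because geodesics converge exponentially, $\nu$ then barely depends on $\mu$, and the linearized equation is almost $\dot v=-v$.

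Section~\ref{sec:background} collects the coarse geometry. Section~\ref{sec:manifold} replaces the space of measures by a finite-dimensional manifold. In Section~\ref{sec:fields} we define the fields $V_o$ and find one cocompact region which traps all of them. Section~\ref{sec:orbits} estimates the speed and the derivative of the flow, and Section~\ref{sec:infinity} constructs the action at infinity.

\section{Background}\label{sec:background}

\subsection{Setup}
Finite and virtually cyclic groups act faithfully as convex cocompact groups of M\"obius transformations, so we assume that $G$ is non-elementary. We write $\gp xyo=\frac12(d(o,x)+d(o,y)-d(x,y))$ for the Gromov product, $\delta_g$ for the unit mass at $g$, and $t^+=\max\{t,0\}$. Measures on $G$ are regarded as elements of the real Hilbert space $\ell^2(G)$.

The following theorem is due to Mineyev \cite{Mineyev}, in the form given by Nica and \v{S}pakula \cite{NS}. One can take a small multiple of the Green metric of a finitely supported symmetric random walk.

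\begin{theorem}\label{thm:metric}
There are a left-invariant metric $d$ on $G$, quasi-isometric to a word metric, and a constant $c_0\ge1$ such that:
\begin{enumerate}[label=(d\arabic*)]
\item\label{d1} for all $x,y$ and $0\le t\le d(x,y)$, there is $z$ with $d(x,z)\le t+c_0$ and $d(z,y)\le d(x,y)-t+c_0$;
\item\label{d2} $e^{-\gp xyo}\le e^{-\gp xzo}+e^{-\gp zyo}$ for all $o,x,y,z$.
\end{enumerate}
\end{theorem}

For any four points, consider the sums
\[U=d(x,y)+d(x',y'),\quad U'=d(x,y')+d(x',y),\quad U''=d(x,x')+d(y,y').\]
Property \ref{d2} says that $e^{U/2}$, $e^{U'/2}$ and $e^{U''/2}$ satisfy the triangle inequality. Hence
\begin{gather}
U\le\max\{U',U''\}+2,\label{eq:four}\\
|U-U'|\le2\exp\bigl(\tfrac12(U''-\min\{U,U'\})\bigr).\label{eq:strong}
\end{gather}

\begin{convention}\label{conv}
We fix $d$ and $r$. The letter $C$ denotes positive constants which depend only on $(G,d)$. We fix $L\ge200r$, large compared with the finitely many such constants that occur. We write $C^*$ for constants which may also depend on $L$, on the choices made in the construction, and on an order of differentiation. Finally, $\psi\colon\R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
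\end{convention}

A ball of radius $\rho\ge1$ in $G$ has at most $e^{C\rho}$ points. In place of geodesics we use the \emph{tubes} $\cT_c(o,x)=\{g\mid\gp oxg\le c\}$.

\begin{lemma}\label{lem:tube}
Let $g,g'\in\cT_c(o,x)$ and $z\in G$. Then
\begin{enumerate}
\item $d(g,g')\le|d(o,g)-d(o,g')|+2c+2$;
\item $\gp ozg\le\bigl(\gp ozx-d(x,g)\bigr)^++2c+1$.
\end{enumerate}
In particular, if $c\le C$, the tube meets a ball of radius $\rho\ge 1$ in at most $C\rho$ points.
\end{lemma}

\begin{proof}
Apply \eqref{eq:four} to $d(g,g')+d(o,x)$ for (1), and to $d(g,z)+d(o,x)$ for (2). In each case use $d(o,g)+d(g,x)\le d(o,x)+2c$, and the same for $g'$.
\end{proof}

\subsection{Centers of measures}
For a measure $\mu$ on $G$ put
\[I_\mu(x)=\sum_g\mu(g)\,d(x,g)^2,\qquad\Var\mu=\min_xI_\mu(x).\]
A \emph{center} of a probability measure $\mu$ is a point $x$ with $I_\mu(x)\le\Var\mu+3$.

\begin{lemma}\label{lem:center}
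Let $\mu$ be a probability measure with $\Var\mu\le(5L)^2$.
\begin{enumerate}
\item Any two centers of $\mu$ are within $C\sqrt L$ of each other.
\item If $x$ is a center, then $d(x,z)\le\int d(g,z)\,d\mu(g)+C\sqrt L$ for every $z\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\int d(x,g)\,d\mu\le6L$ for every center $x$.

(1) Let $x,x'$ be centers at distance $D$, and let $m$ be a midpoint given by \ref{d1}. For $g\in G$ let $u\ge v$ be its distances to $x$ and $x'$. By \eqref{eq:four}, $d(m,g)\le u-D/2+C$. Since $v\ge|u-D|$, we have $(u-D/2)^2\le\frac12(u^2+v^2)-D^2/4$. Squaring and integrating gives $\Var\mu\le I_\mu(m)\le\Var\mu-D^2/4+CL$.

(2) Put $s=\sqrt L$. We may assume $d(x,z)\ge s$. Let $y$ be the point given by \ref{d1} at distance about $s$ from $x$ towards $z$. For $g\in G$ put $u=d(x,g)$ and $v=d(g,z)-d(x,z)$, so that $|v|\le u$. By \eqref{eq:four}, $d(y,g)\le\max\{s+v,u-s\}+C$. Both $(s+v)^2$ and $(u-s)^2$ are at most $u^2+2sv+s^2$. Therefore
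\[I_\mu(x)-3\le I_\mu(y)\le I_\mu(x)+2s\int v\,d\mu+CL,\]
and $\int v\,d\mu\ge-C\sqrt L$.
\end{proof}

\subsection{Blurred points on geodesics}
For $o,x\in G$ and real $t\le d(o,x)$, we define a probability measure which stands for the point at distance $t^+$ from $o$ on the way to $x$. Put
\[k(g)=\psi\Bigl(\frac{\gp oxg}{c_0}\Bigr)\,\psi\Bigl(\frac{(d(o,g)-t)^2}{c_0^2}\Bigr),\qquad
\nu(o,x,t)=\psi(t)\,\delta_o+(1-\psi(t))\,\frac{k}{\sum_gk(g)}.\]
For $t\le1$ this means $\nu=\delta_o$. For $t\ge0$ the denominator is at least $1$, by \ref{d1}.

\begin{lemma}\label{lem:nu}
\begin{enumerate}
\item Each $g\in\supp\nu(o,x,t)$ lies in $\cT_{2c_0}(o,x)$ and satisfies $|d(o,g)-t^+|\le C$. Moreover $\|\partial_t\nu\|\le C$.
\item If $s\ge0$ and $d(o,x),d(o,x')\ge t+s$, then
\[\|\nu(o,x,t)-\nu(o,x',t)\|\le Ce^{d(x,x')/2-s}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The description of the support is immediate. By Lemma~\ref{lem:tube} it has at most $C$ points, which gives the bound on $\partial_t\nu$. If $d(o,g)\le t+2c_0$, then \eqref{eq:strong}, with $y=g$ and $y'=o$, gives $|\gp oxg-\gp o{x'}g|\le Ce^{d(x,x')/2-s}$. This implies (2).
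\end{proof}

\section{A finite-dimensional manifold of measures}\label{sec:manifold}

A solution of $\dot\mu=-\mu+\nu$ leaves an infinite tail behind it. To work in finite dimensions we keep exact track only of the coordinates near the center of $\mu$. The tail is carried along by parallel transport in a vector bundle.

\subsection{Discarding small masses}
Let $\cC$ be the set of probability measures $\mu$ for which there is $x\in G$ with
\begin{equation}\label{eq:C}
I_\mu(x)\le(5L)^2\quad\text{and}\quad\mu\{g\mid d(x,g)>20L(1+s)\}\le e^{-s}\ \text{ for all }s\ge0.
\end{equation}
For fixed $x$ these conditions define a compact subset of $\ell^2(G)-\{0\}$.

Let $\theta=e^{-L^3}$. Choose a smooth function $\Theta\colon\R\to\R$ with $0\le\Theta(s)\le s^+$ and $0\le\Theta'\le3$, such that $\Theta(s)=0$ for $s\le\theta$ and $\Theta(s)=s$ for $s\ge2\theta$. We apply $\Theta$ coordinatewise to functions on $G$, and set
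\[\cB=\{\Theta(\mu+f)\mid\mu\in\cC,\ \|f\|_\infty\le\theta/2\}.\]
An \emph{anchor} of $b\in\cB$ is a point $z$ with $I_b(z)\le\Var b+2$.

\begin{lemma}\label{lem:anchor}
Let $b=\Theta(\mu+f)$ be as above. Then $b\ne0$, and every anchor of $b$ is a center of $\mu$. The set $\{g\mid\mu(g)>\theta/2\}$ contains $\supp b$ and lies within $22L^4$ of each anchor.
\end{lemma}

\begin{proof}
Let $x$ be as in \eqref{eq:C}. Pointwise, $|b-\mu|\le\min\{\mu,3\theta\}$. Use the bound $3\theta$ on the ball of radius $L^2$ about $x$, which has at most $e^{CL^2}$ points, and use \eqref{eq:C} outside it. This gives $\sum_g|b(g)-\mu(g)|(1+d(x,g))^2\le L^{-3}$. Hence $b\neq 0$, and
\[|I_b(z)-I_\mu(z)|\le L^{-3}(1+d(x,z))^2.\]
Since $\sqrt{I_\mu(z)}\ge d(x,z)-5L$, all anchors of $b$ and all centers of $\mu$ lie within $20L$ of $x$. There $|I_b-I_\mu|\le\frac12$, so anchors are centers. The last statement follows from \eqref{eq:C} with $s=L^3+1$.
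\end{proof}

In particular, $\cB$ is the union of the translates of a compact set of nonzero functions with a common finite support. So $G$ acts properly and cocompactly on $\cB$.

\subsection{A bundle with many parallel sections}
The point of the next proposition is that the curvature bound does not depend on $R$.

\begin{proposition}\label{prop:bundle}
There are an invariant open neighborhood $\cU$ of $\cB$ in $\ell^2(G)$, a smooth $G$--bundle of Hilbert spaces $\cE\to\cU$, a smooth equivariant family of linear isometric embeddings $u_b\colon\ell^2(G)\to\cE_b$, and a constant $Q\ge 1$ with the following property. For every $R\ge50L^4$ there is a smooth $G$--subbundle $E\subset\cE$ of finite rank, with an invariant metric connection $\nabla$, such that for all $b\in\cB$:
\begin{enumerate}
\item the curvature of $\nabla$ at $b$ has norm at most $Q$;
\item if $d(g,\supp b)\le R$, then $u(\delta_g)$ is a parallel section of $E$ near $b$.
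\end{enumerate}
\end{proposition}

\begin{proof}
Cover $\cB$ by the translates of finitely many open balls $U_i$, centered at points $b_i\in\cB$, of radius less than $\|b_i\|/2$. If two of these translates meet, their centers are not orthogonal, so the supports of the centers meet. Likewise, if $b\in\cB\cap\gamma U_i$, then $\supp b$ meets $\supp\gamma b_i$. Thus $G$ acts properly and cocompactly on the nerve of the cover.

We first deal with torsion. By L\"uck and Oliver \cite[Corollary 2.7]{LO}, a cocompact proper $G$--complex carries a $G$--vector bundle whose fibers are nonzero multiples of the regular representations of the stabilizers. Pulling back from the nerve gives a Euclidean bundle $\cV$ of this kind near $\cB$. We may take $\cV$ smooth: write it as the image of an equivariant family of projections in $\ell^2(G)^m$, smooth the family with a partition of unity, and pass to spectral projections. If $G$ is torsion-free, one can simply take $\cV$ to be the trivial line bundle.

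Let $F_i$ be the finite stabilizer of $b_i$. Choosing the cover finer, we may assume that $\gamma U_i\cap U_i=\emptyset$ for $\gamma\notin F_i$, and that $\cV$ has orthonormal sections $v_{i,f}$ over $U_i$, indexed by $f\in F_i$, with $f'v_{i,f}=v_{i,f'f}$. We may also assume that these sections are parallel for some invariant metric connection on $\cV$. Let $\cV_i$ denote $\cV$ with this connection. Choose smooth invariant functions $\chi_i$, supported in $GU_i$, with $\sum\chi_i^2=1$ on an invariant neighborhood $\cU$ of $\cB$. Set
\[\cE=\bigoplus_i\cV_i\otimes\ell^2(F_i\backslash G),\]
where $G$ acts trivially on the second factors, and let $\nabla^0$ be the product connection.

Fix representatives for the cosets $F_i\backslash G$. For $g\in G$ define a section $e_{g,i}$ over $GU_i$ as follows. On $\gamma U_i$, write $\gamma^{-1}g=f\tau$ with $f\in F_i$ and $\tau$ a representative, and put
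\[e_{g,i}=\gamma v_{i,f}\otimes\delta_{F_i\tau}.\]
This depends only on $\gamma F_i$. Where defined, the $e_{g,i}$ are orthonormal and $\nabla^0$--parallel, and $\gamma e_{g,i}=e_{\gamma g,i}$. So $u(\delta_g)=\sum_i\chi_ie_{g,i}$ defines an equivariant isometric embedding.

Given $R$, obtain $E$ by keeping only the cosets $F_i\tau$ with $d(\tau,\supp b_i)\le3R$. Let $\kappa_g(b)$ be the sum of $\chi_i(b)^2$ over those $i$ for which $b$ lies in a translate $\gamma U_i$ with $d(g,\supp\gamma b_i)\le2R$. Define
\[\nabla=\nabla^0+\sum_g\kappa_g\sum_{i,j}(\chi_i\,d\chi_j-\chi_j\,d\chi_i)\;e_{g,i}\otimes e_{g,j}^*.\]
Supports of elements of $\cB$ have diameter at most $R$, so the sections occurring here lie in $E$. The added term is invariant and skew-symmetric. It is block diagonal with respect to $g$, and the coefficients in each block are bounded on $\cB$, together with their derivatives, independently of $g$ and $R$. The curvature of $\nabla^0$ is that of the $\cV_i$. This proves (1).

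In the situation of (2), $\kappa_g=1$ near $b$. As $\sum\chi_j\,d\chi_j=0$, the added term sends $u(\delta_g)$ to $-\sum_id\chi_i\,e_{g,i}=-\nabla^0u(\delta_g)$.
\end{proof}

We now fix
\begin{equation}\label{eq:constants}
\epsilon=\min\Bigl\{\frac\theta4,\frac1{300Q}\Bigr\},\qquad s_0=\log\frac8\epsilon,\qquad R=20L(1+s_0)+50L^4,
\end{equation}
together with the corresponding $E$ and $\nabla$.

\subsection{The manifold $M$}
Write points of $E$ as $(b,w)$, with $w\in E_b$.

\begin{definition}
Let $M$ be the set of $(b,w)\in E$ such that
\[b=\Theta(u_b^*w)\qquad\text{and}\qquad\|w-u_b\mu\|<\epsilon\ \text{ for some }\mu\in\cC.\]
\end{definition}

For such a point $\|u_b^*w-\mu\|<\epsilon$, so $b\in\cB$ and Lemma~\ref{lem:anchor} applies to $b$ and $\mu$. Thus $G$ acts properly on $M$. The subset of $M$ on which $\|w-u_b\mu\|\le\epsilon/2$ for some $\mu\in\cC$ is closed and cocompact.

\begin{lemma}\label{lem:M}
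The set $M$ is a smooth finite-dimensional submanifold of $E$. Sending a tangent vector at $(b,w)$ to the covariant derivative $v$ of $w$ along it is an isomorphism $T_{(b,w)}M\to E_b$. The corresponding derivative $b'$ of $b$ is supported in $\supp b$, and $\|b'\|\le3\|v\|$.
\end{lemma}

\begin{proof}
Fix a point of $M$ and a corresponding $\mu$, and let $Z=\{g\mid\mu(g)>\theta/2\}$. Near this point of $E$, the function $\Theta(u_b^*w)$ is supported in $Z$, and the sections $u(\delta_g)$, $g\in Z$, are parallel. Extend them to a local orthonormal frame. In the resulting trivialization, $M$ is the graph of the smooth map $w\mapsto b=\Theta(w|_Z)$. So it is a manifold whose dimension is the rank of $E$. For $g\in Z$ the derivative of the coordinate $\langle w,u(\delta_g)\rangle$ is $\langle v,u(\delta_g)\rangle$. This gives the claims about $b'$. In particular $v=0$ forces $b'=0$, and then the tangent vector vanishes.
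\end{proof}

We identify $TM$ with the pullback of $E$ in this way. This gives $M$ an invariant Riemannian metric. Define smooth functions on $M$ by
\[\tilde a_x=\prod_{z\in G}\psi\bigl(I_b(x)-I_b(z)\bigr),\qquad a_x=\tilde a_x\Big/\sum_{y}\tilde a_y.\]
Here $\tilde a_x=1$ if $x$ minimizes $I_b$, and $\tilde a_x$ vanishes locally unless $x$ is an anchor. So $(a_x)$ is a probability vector carried by the anchors. For an anchor $x$, a factor of $\tilde a_x$ is locally equal to $1$ unless $z$ is also an anchor. By Lemmas~\ref{lem:center} and~\ref{lem:anchor}, the set of anchors has diameter at most $C\sqrt L$, hence at most $e^{C\sqrt L}$ elements. With a prime denoting the derivative along a tangent vector, we obtain
\begin{equation}\label{eq:da}
\sum_x|a_x'|\le e^{C\sqrt L}\max\{|I_b(z)'|\mid z\text{ is an anchor of }b\}.
\end{equation}

\section{An equivariant family of vector fields}\label{sec:fields}

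\subsection{Definition of the fields}
We work on $M\times\R$, with the product metric, and write its points as $p=(b,w,l)$. Let $x(p)$ denote any anchor of $b$. For $o\in G$ put
\[B_o=\sum_xa_x\,d(o,x),\qquad h_o=B_o-l.\]
The function $h_o$ is the clock, and $l$ measures how far the anchors lag behind it.

Choose a smooth nondecreasing function $q\colon\R\to[L/4,3L]$ with $q(l)=l$ on $[L/2,2L]$. The new mass is the probability measure
\[N_o=\sum_xa_x\,\nu\bigl(o,x,B_o-q(l)\bigr).\]
This is defined, since $|B_o-d(o,x)|\le C\sqrt L$ for all anchors $x$. By Lemma~\ref{lem:nu},
\begin{equation}\label{eq:suppN}
\supp N_o\text{ lies within }3L+C\sqrt L\text{ of every anchor.}
\end{equation}
So $X_o=-w+u_bN_o$ lies in $E_b=T_{(b,w)}M$, and $\|X_o\|\le3$. Since $\sum a_x'=0$, the derivative $dB_o$ is bounded on $M$, uniformly in $o$.

Choose smooth, odd, nondecreasing functions $\sigma$ and $\omega$ as follows. We require $\sigma(h)=h$ near $0$ and $\sigma(h)=L$ for $h\ge L$. We require $\omega=0$ on $[-3L,3L]$ and $\omega(4L)>3\sup_o\sup_M\|dB_o\|+L+1$.

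\begin{definition}
Let $V_o$ be the vector field on $M\times\R$ with components $X_o$ and $dB_o(X_o)+\sigma(h_o)-\omega(l)$. Its orbits are the solutions of
\begin{equation}\label{eq:ode}
\nabla_tw=-w+u_bN_o,\qquad\dot h_o=-\sigma(h_o)+\omega(l).
\end{equation}
\end{definition}

By construction $g_*V_o=V_{go}$. Let $p_o$ be the point with $b=\delta_o$, $w=u_b\delta_o$ and $h_o=0$. Near $p_o$ we have $N_o=\delta_o$, the section $u(\delta_o)$ is parallel, and $\dot h_o=-h_o$. So $V_o$ vanishes at $p_o$, and its derivative there is $-\mathrm{Id}$.

\begin{lemma}\label{lem:dependence}
On any cocompact subset of $M\times\R$, the derivatives of $V_o$ of each order $k\ge0$ are bounded uniformly in $o$, and those of $V_o-V_{o'}$ at $p$ are bounded by $C^*e^{-\gp o{o'}{x(p)}}$.
\end{lemma}

\begin{proof}
By equivariance it suffices to work near one point, with anchor $x$. Let $\Delta_o$ be the vector of differences $d(o,g)-d(o,x)$, for $g$ in the ball of radius $4L$ about $x$. These vectors form a bounded set. For all but finitely many $o$ we have $\sigma(h_o)=L$ and $\psi(B_o-q(l))=0$ near our point. Then $V_o$ is given by one smooth formula in $p$ and $\Delta_o$, whose denominators are at least $1$. This proves the first claim. By \eqref{eq:strong}, the entries of $\Delta_o-\Delta_{o'}$ are at most $2e^{4L}e^{-\gp o{o'}x}$ in absolute value, which proves the second. (If $o$ or $o'$ is one of the finitely many exceptions, then $\gp o{o'}x\le C^*$, and the first claim suffices.)
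\end{proof}

\subsection{Paths that follow the fields}
We need a region which traps all of the $V_o$ at once, so we consider paths which may change their destination at will. An \emph{$\eta$--path} is a finite concatenation of $C^1$ paths $c$ in $M\times\R$, each satisfying $\|\dot c-V_o\|<\eta$ for some $o$. Fix $\eta=\epsilon/4$. Let $\cR$ be the set of endpoints of $\eta$--paths which start at one of the points $p_o$. It is nonempty, open and $G$--invariant.

Let $(b_t,w_t,l_t)$ be such a path, extended to negative times as the constant orbit $p_o$. Let $N_t$ be the new mass for the field in use at time $t$. The \emph{measure of the path} is
\[\mu_t=\int_0^\infty e^{-s}N_{t-s}\,ds,\qquad\text{which satisfies}\quad\dot\mu_t=-\mu_t+N_t.\]

\begin{proposition}\label{prop:paths}
For all $t$ we have $\mu_t\in\cC$, $\|w_t-u_{b_t}\mu_t\|\le\epsilon/2$ and $|l_t|\le4L$. In particular the anchors of $b_t$ are centers of $\mu_t$, and the closure of $\cR$ in $M\times\R$ is cocompact.
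\end{proposition}

\begin{proof}
The bound on $l_t$ follows from the choice of $\omega$. For the rest, write $x_t$ for an arbitrary anchor of $b_t$, and suppose that
\begin{equation}\label{eq:bootstrap}
I_{\mu_t}(x_t)\le(5L)^2\quad\text{for all }t\le t_1.
\end{equation}
This is true for $t_1=0$. We show that the conclusions hold for $t\le t_1$, and that the bound \eqref{eq:bootstrap} improves to $(4L)^2$. Anchors at nearby times are within $C\sqrt L$ of each other, and $I_{\mu_t}(x)$ is continuous in $t$. So \eqref{eq:bootstrap} then holds along the whole path.

If $0\le s\le1$, then $\mu_t\ge e^{-1}\mu_{t-s}$, so $I_{\mu_{t-s}}(x_t)\le e(5L)^2$. It follows that $d(x_t,x_{t-s})\le5L(1+\sqrt e)\le14L$. With \eqref{eq:suppN}, this shows that for all $s\ge 0$,
\begin{equation}\label{eq:history}
\supp N_{t-s}\text{ lies within }20L(1+s)\text{ of }x_t.
\end{equation}
Hence $\mu_t\in\cC$.

Let $P_s$ be parallel transport in $E$ along the path, from time $t-s$ to time $t$. By \eqref{eq:ode}, $w_t$ is within $\eta$ of
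\[\int_0^\infty e^{-s}P_s\bigl(u_{b_{t-s}}N_{t-s}\bigr)\,ds.\]
Let $s\le s_0$ and $g\in\supp N_{t-s}$. By \eqref{eq:history} and \eqref{eq:constants}, $g$ is within $R$ of the support of $b$ at all times in $[t-s,t]$, so $u(\delta_g)$ is parallel there. The integrand therefore equals $e^{-s}u_{b_t}N_{t-s}$ for $s\le s_0$, and
\[\|w_t-u_{b_t}\mu_t\|\le\eta+2e^{-s_0}=\epsilon/2.\]

By Lemma~\ref{lem:anchor}, $x_t$ is a center of $\mu_t$. So it is within $C\sqrt L$ of a minimizer $z$ of $I_{\mu_t}$, and \eqref{eq:suppN} gives $I_{N_t}(z)\le15L^2$. The upper right derivative of the continuous function $\Var\mu_t$ is therefore at most $-\Var\mu_t+15L^2$. Hence $\Var\mu_t\le15L^2$, and $I_{\mu_t}(x_t)\le(4L)^2$.
\end{proof}

\subsection{A common trapping region}
We smooth $\cR$ by mollifying, as is usual in the construction of Lyapunov functions.

\begin{lemma}\label{lem:trap}
There is a smooth, invariant, nonzero function $J\colon M\times\R\to[0,1]$ which vanishes outside $\cR$ and satisfies $dJ(V_o)\ge\frac\eta4\|dJ\|$ for all $o$.
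\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dependence} and Proposition~\ref{prop:paths}, the following holds for all small $\varrho>0$. If $c$ is an $\eta'$--path in $\cR$ with $\eta'\le\eta$, and $v$ is a Levi-Civita parallel field along $c$ with $\|v\|\le\varrho$, then $\exp_c(v)$ is an $(\eta'+\eta/3)$--path.

Let $\cR'$ be the open set of points whose closed $\varrho$--ball lies in $\cR$. It is nonempty if $\varrho$ is small. Since $\eta$--paths cannot leave $\cR$, it follows that $\frac{2\eta}3$--paths cannot leave $\cR'$. Let $J(p)$ be the average of $1_{\cR'}\circ\exp_p$ against a fixed smooth radial probability density supported in $\|v\|<\varrho$, and let $J=0$ far from $\cR$. This function is smooth and invariant, and vanishes outside $\cR$. By the first paragraph it is nondecreasing along $\frac\eta3$--paths. So $dJ(V_o+v)\ge0$ whenever $\|v\|\le\eta/4$.
\end{proof}

\section{Orbits travel fast and contract slowly}\label{sec:orbits}

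In this section $o=1$. We write $V=V_1$, $h=h_1$ and $|p|=B_1(p)$.

\subsection{Progress of an orbit}
Call a point $p=(b,w,l)$ \emph{regular} if $|p|>10L$, $L/2<l<2L$, and $\supp b$ has at most $L^5$ elements.

Let $p(t)$, $t\ge0$, be an orbit of $V$ starting in $\cR$. It continues an $\eta$--path that starts at some $p_o$. So it is defined for all $t\ge0$, and it has a measure $\mu_t$ to which Proposition~\ref{prop:paths} applies. Let
\[H(t)=\int d(1,g)\,d\mu_t(g).\]
By Lemma~\ref{lem:center}, $H(t)-6L\le|p(t)|\le H(t)+C\sqrt L$.

\begin{proposition}\label{prop:progress}
\begin{enumerate}
\item We have $\dot H\le-L/8$ whenever $H\ge L$, and $p(t)\to p_1$ as $t\to\infty$.
\item If $t\ge3L^3$ and $H(t)\ge20L$, then $p(t)$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma~\ref{lem:nu},
\begin{equation}\label{eq:H}
\bigl|\dot H+H-(|p|-q(l))^+\bigr|\le C.
\end{equation}
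As $q\ge L/4$, this gives $\dot H\le\max\{-L/8,\,C-H\}$. So the first claim holds, and eventually $H\le C+1$. From then on $|p|<L/4$ and $N_t=\delta_1$. Thus $w-u_b\delta_1$ decays like $e^{-t}$, and $b\to\delta_1$. Both terms of $\dot h=-\sigma(h)+\omega(|p|-h)$ push $h$ towards $0$, so $h\to0$.

(2) We first show that the measure settles into one tube. Let $z$ be a center of $\mu_0$. Put
\[f(g)=\gp1zg,\qquad F(t)=\int f\,d\mu_t,\]
so that $F(0)\le6L$. Apply Lemma~\ref{lem:center}(2) to the points $1$ and $z$. It shows that $f(x)\le F+C\sqrt L$ for each anchor $x$. A point $g\in\supp N_t$ lies in $\cT_{2c_0}(1,x)$ for some anchor $x$, and either $d(1,g)\le C$ or $d(x,g)\ge L/5$. By Lemma~\ref{lem:tube}(2),
\[f(g)\le(F-L/8)^++c_1,\qquad\text{so}\qquad\dot F\le-\min\{F,L/8\}+c_1,\]
where $c_1$ depends only on $(G,d)$. Hence for $t\ge60$ we have $F\le L/8$, and $N_t$ is supported in $\cT_{c_1}(1,z)$.

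Now let $t\ge2L^3$. Then $F\le c_1+1$, and the mass of $\mu_t$ outside this tube is less than $\theta/2$. By Lemma~\ref{lem:anchor}, $\supp b$ lies in the intersection of the tube with a ball of radius $22L^4$. So it has at most $L^5$ elements. Also, every anchor $x$ satisfies
\[d(1,x)\ge d(1,z)-\int d(g,z)\,d\mu_t-C\sqrt L=H-2F-C\sqrt L.\]
Thus $|p|$ and $H$ differ by at most $C\sqrt L$.

It remains to control $l$. The function $\tilde l=H-h$ is within $C\sqrt L$ of $l$. As long as $H\ge20L$ we have $\sigma(h)=L$, and \eqref{eq:H} shows that the derivative of $\tilde l$ is within $C\sqrt L$ of $L-q(l)-\omega(l)$. So $\tilde l$ decreases at rate at least $L/10$ when $\tilde l\ge5L/4$, and increases at that rate when $\tilde l\le3L/4$. Since $|\tilde l|\le5L$, it lies in $[3L/4,5L/4]$ after a further time $60$. By (1), $H(t)\ge 20L$ implies $H\ge20L$ at all earlier times, so this proves (2).
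\end{proof}

\subsection{The linearized flow}
Use $h$ rather than $l$ as the last coordinate, and write tangent vectors as $(v,h')$ with $v\in E_b$. Since $dB_1$ is bounded, $\|v\|+|h'|$ is comparable to the Riemannian norm, up to a factor $C^*$.

\begin{proposition}\label{prop:linear}
Along an orbit segment consisting of regular points, a solution $(v,h')$ of the linearized equation has $h'$ constant, and
\[\|\nabla_tv+v\|\le\tfrac12\|v\|+C|h'|.\]
\end{proposition}

\begin{proof}
Near a regular point $\dot h=-L$ and $N_1=\sum_xa_x\nu(1,x,h)$. So $h'$ is constant. Let $\Omega$ be the curvature of $\nabla$. Differentiating \eqref{eq:ode} along a family of orbits gives
\[\nabla_tv=-v+u_b\Bigl(\sum_xa_x'\,\nu(1,x,h)+h'\sum_xa_x\,\partial_h\nu(1,x,h)\Bigr)+\Omega(\dot b,b')\,w.\]
The term containing $h'$ has norm at most $C|h'|$, by Lemma~\ref{lem:nu}(1).

For the first sum, regularity and Lemmas~\ref{lem:anchor} and~\ref{lem:M} give $|I_b(z)'|\le L^{11}\|v\|$ for every anchor $z$. By \eqref{eq:da}, $\sum|a_x'|\le e^{C\sqrt L}\|v\|$. Every anchor $x$ has $d(1,x)\ge h+L/2-C\sqrt L$. So by Lemma~\ref{lem:nu}(2), the measures $\nu(1,x,h)$ in the sum differ from each other by at most $e^{C\sqrt L-L/2}$. Since $\sum a_x'=0$, the sum has norm at most $e^{C\sqrt L-L/2}\|v\|\le\frac14\|v\|$.

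Finally, $\Omega$ annihilates parallel sections. By \eqref{eq:C}, \eqref{eq:constants} and the definition of $M$, the vector $w$ is within $2\epsilon$ of the span of the $u_b\delta_g$ with $d(g,\supp b)\le R$. Also $\|\dot b\|\le9$ and $\|b'\|\le3\|v\|$. So the curvature term has norm at most $54Q\epsilon\|v\|\le\frac14\|v\|$.
\end{proof}

\subsection{The manifold $Y$}
The function $J$ of Lemma~\ref{lem:trap} has cocompact support. By Sard's theorem there is an interval $[j,j']\subset(0,\max J)$ of regular values. Let $K=\{J\ge j\}\subset\cR$. This is an invariant, cocompact manifold with nonempty boundary.

On $J^{-1}[j,j']$, replace each $V_o$ by a convex combination of $V_o$ and $\operatorname{grad}J$, with weights depending only on $J$, which equals $\operatorname{grad}J$ near $\partial K$ and $V_o$ near $J^{-1}(j')$. Orbits cross this collar inwards in bounded time. Now attach an infinite collar, forming
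\[Y=K\cup\bigl(\partial K\times[0,\infty)\bigr),\]
in such a way that $\operatorname{grad}J$ extends smoothly as the unit field pointing towards $K$. Extend the metric to a complete invariant metric.

We keep the name $V_o$ for the resulting complete fields. They satisfy $g_*V_o=V_{go}$, they obey Lemma~\ref{lem:dependence} on $K$, and \emph{they all coincide outside $K$}. Let $\varphi_t$ be the flow of $V=V_1$. By Proposition~\ref{prop:progress} every orbit converges to $p_1$, so $Y$ and $K$ are connected. Let $D\subset\inter K$ be a small round ball about $p_1$, and let $S=\partial D$. Then
\begin{equation}\label{eq:polar}
S\times\R\to Y-\{p_1\},\qquad(y,t)\mapsto\varphi_{-t}(y),
\end{equation}
is a diffeomorphism. Let $\pi\colon Y-\{p_1\}\to S$ be the projection along orbits.

\begin{proposition}\label{prop:summary}
There is $c>0$ such that, for $p\in K$ and $t\ge0$:
\begin{enumerate}
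\item\label{fast} if $\varphi_t(p)\notin\inter D$, then $|\varphi_t(p)|\le|p|-Lt/8+C^*$;
\item\label{slow} the derivatives of order $k\ge1$ of $\varphi_t$ at $p$, and of $\varphi_{-t}$ at $\varphi_t(p)$, are bounded by $C^*e^{3kt}$;
\item\label{contract} if $p\notin\inter D$, then $\|D\pi(p)\|\le C^*e^{-c|p|}$.
\end{enumerate}
\end{proposition}

Here and below, derivatives are measured in normal coordinate charts of a fixed radius centered at points of $K$.

\begin{proof}
The forward orbit of $p$ divides into four successive parts, some of which may be empty.
\begin{itemize}
\item The first has length at most $C^*$. In it the orbit crosses the collar and then runs for time $3L^3$.
\item The second lasts as long as $H\ge20L$. It consists of regular points, and along it $\dot H\le-L/8$.
\item The third lasts until the orbit enters $D$. It begins in the compact set $\{p\in K\mid|p|\le21L\}$, which is attracted to $p_1$. So it has length at most $C^*$.
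\item The fourth lies in $D$, where the derivative of $V$ is close to $-\mathrm{Id}$.
\end{itemize}
This proves \eqref{fast}.

By Proposition~\ref{prop:linear}, the logarithmic derivative of $\|v\|+C|h'|$ lies in $[-2,2]$ during the second part. Hence $D\varphi_t(p)$ and its inverse have norm at most $C^*e^{2t}$. Choose $T$ with $C^*e^{2T}\le e^{3T}$. Along orbit segments in $K$, the maps $\varphi_{\pm T}$ have first derivative at most $e^{3T}$ and bounded higher derivatives. Let $m_k(i)$ be the supremum of the $k$th derivatives of their $i$th iterates along such segments. By the chain rule and induction on $k$, for $k\ge2$,
\[m_k(i+1)\le e^{3T}m_k(i)+C^*e^{3kiT}.\]
This gives \eqref{slow}.

For \eqref{contract}, note that the second part has length at least $|p|/C^*-C^*$, since $V$ is bounded. At its start $dh(V)=-L$, so any vector differs by a multiple of $V$ from a vector with $h'=0$ which is at most $C^*$ times as long. By Proposition~\ref{prop:linear} such a vector shrinks at least as fast as $e^{-t/2}$. Since $\pi\circ\varphi_t=\pi$, the claim follows.
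\end{proof}

\section{The action at infinity}\label{sec:infinity}

Replace the coordinate $t$ in \eqref{eq:polar} by $s=e^{-t}$, and add the points with $s=0$. This gives a smooth manifold $\overline Y$. It is $D$ with a collar attached, so it is a closed ball, and its boundary is a copy of $S$.

\subsection{A limit of conjugates}
For $g\in G$ let
\[\Phi_t=\varphi_t\circ g\circ\varphi_{-t}.\]
Since $g_*V=V_g$, we have $\partial_t\Phi_t=\bigl(D\varphi_t\cdot(V-V_g)\bigr)\circ g\circ\varphi_{-t}$. This vanishes near $p$ unless $\varphi_{-t}(p)\in K$. If $\varphi_{-t}(p)\in K$, let $x$ be an anchor of that point. Then $gx$ is an anchor of $g\varphi_{-t}(p)$, and $\gp1g{gx}=d(1,x)-\gp{g^{-1}}x1$. So Lemma~\ref{lem:dependence}, Proposition~\ref{prop:summary}\eqref{slow} and the chain rule give
\begin{equation}\label{eq:wave}
\|D^k\partial_t\Phi_t(p)\|\le C^*\exp\Bigl((6k+3)t-d(1,x)+\gp{g^{-1}}x1\Bigr),
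\end{equation}
with $C^*$ independent of $g$.

\begin{proposition}\label{prop:extend}
As $t\to\infty$, the maps $\Phi_t$ converge in $C^r$ on compact sets to a self-map $\Phi_\infty$ of $Y-\{p_1\}$. The action of $G$ on $Y$ extends to an action on $\overline Y$ by $C^r$ diffeomorphisms, in which $g$ acts on the boundary by $\rho(g)=\pi\circ\Phi_\infty|_S$.
\end{proposition}

\begin{proof}
Let $p$ range over a compact subset of $Y-\{p_1\}$. Implied constants may depend on this set and on $g$. In \eqref{eq:wave} we have $\gp{g^{-1}}x1\le d(1,g)$, and Proposition~\ref{prop:summary}\eqref{fast} gives $d(1,x)\ge Lt/8-O(1)$. Since $L\ge200r$,
\begin{equation}\label{eq:decay}
\|D^k\partial_t\Phi_t(p)\|=O\bigl(e^{-(r+3)t}\bigr)\qquad\text{for }0\le k\le r.
\end{equation}
This proves convergence. Suppose $\Phi_\infty(p)=p_1$. Near $p_1$, the map $\varphi_{-t}$ multiplies the distance from $p_1$ by at most $e^{2t}$. So $g\varphi_{-t}(p)=\varphi_{-t}\Phi_t(p)$ would converge to $p_1$. This is impossible, because $\varphi_{-t}(p)$ leaves every compact set.

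For $y\in S$ and large $t$, let $(\alpha(y,t),\beta(y,t))$ be the coordinates \eqref{eq:polar} of $\Phi_t(y)$. In these coordinates the flow is a translation, so
\[g(y,t)=\bigl(\alpha(y,t),\,t+\beta(y,t)\bigr),\qquad\Phi_t(y,t')=\bigl(\alpha(y,t+t'),\,t'+\beta(y,t+t')\bigr).\]
By the second formula, \eqref{eq:decay} bounds all derivatives of $(\alpha,\beta)$ of order at most $r+1$ which involve $t$ at least once. Now $\partial_s=-e^t\partial_t$. Therefore, as $s\to0$, the derivatives of $(\alpha,\beta)$ in $(y,s)$ of order at most $r$ converge uniformly; those involving $s$ converge to zero. In the coordinates $(y,s)$ the map $g$ is $(\alpha,se^{-\beta})$, so it extends to a $C^r$ map of $\overline Y$. The extensions form an action, because $Y$ is dense in $\overline Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We check that the action on $\overline Y$ has the stated properties. Let $\Lambda\subset\partial\overline Y$ be the compact set corresponding to
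\[\{y\in S\mid\varphi_{-t}(y)\in K\text{ for all }t\ge0\}.\]
Since $K$ is closed in $Y$ and forward invariant, its closure in $\overline Y$ is $K\cup\Lambda$. In particular $\Lambda$ is $G$--invariant.

\medskip\noindent\emph{The complement of $\Lambda$.}
Every other nonconstant orbit crosses $\partial K$ exactly once, transversely, and outside $K$ the flow commutes with $G$. So there is an equivariant identification
\[\overline Y-\Lambda=K\cup\bigl(\partial K\times[0,\infty]\bigr),\]
which is smooth if we use the coordinate $e^{-t}$ near $t=\infty$. This proves \ref{C2}, and shows that the action is $C^\infty$ off $\Lambda$.

\medskip\noindent\emph{Faithfulness.}
If $g$ acts trivially on $\partial\overline Y$, then by the last step it fixes the hypersurface $\partial K$ pointwise and preserves its sides. Being an isometry of the connected manifold $Y$, it is the identity there. Then $p_g=gp_1=p_1$, so $g=1$.

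\medskip\noindent\emph{The limit set.}
With its length metric, $K$ is a proper geodesic space on which $G$ acts properly and cocompactly. So it is hyperbolic, with Gromov compactification $K\cup\partial G$, and $p\mapsto x(p)$ is a quasi-isometry. Suppose $p,p'\in K$ have large Gromov product at $p_1$. A geodesic between them stays far from $p_1$, and its distance from $p_1$ grows linearly on each side of its nearest point. By Proposition~\ref{prop:summary}\eqref{contract}, its image under $\pi$ is short. Hence the identity of $K$ extends to a continuous map
\[K\cup\partial G\to K\cup\Lambda,\]
which is equivariant by continuity and onto by compactness.

To see that it is injective, suppose a sequence in $K$ converges to $\xi\in\partial G$, and its image under $\pi$ converges to $y$. By Proposition~\ref{prop:summary}\eqref{fast}, the orbit segments from $S$ to the points of the sequence are uniform quasi-geodesics in $K$. They converge on compact sets to the ray $t\mapsto\varphi_{-t}(y)$. So $\xi$ is the endpoint of this ray, and is determined by $y$. We may therefore identify $K\cup\Lambda$ with $K\cup\partial G$, on which $G$ acts as a convergence group with limit set $\partial G$.

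Collapsing the segments $\{p\}\times[0,\infty]$, $p\in\partial K$, gives an equivariant retraction $\overline Y\to K\cup\Lambda$. It is continuous, since the diameters of the segments in $\overline Y$ tend to zero as $p$ leaves compact sets. Each point of $\Lambda$ is its own full preimage. So the convergence property passes to $\overline Y$, and \ref{C1} holds.

\medskip\noindent\emph{Expansion.}
Let $\lambda\in\Lambda=\partial G$. Take $g$ far out along a word geodesic from $1$ to $\lambda$, and let $y=\rho(g)^{-1}\lambda$, regarded as a point of $S$. The anchors $x$ of the points $\varphi_{-t}(y)$ follow a uniform quasi-geodesic from $1$ to $g^{-1}\lambda$, and $1$ lies on a word geodesic from $g^{-1}$ to $g^{-1}\lambda$. So $\gp{g^{-1}}x1\le C^*$, independently of $g$ and $t$.

Now integrate \eqref{eq:wave} for $k=0,1$, starting from the isometry $\Phi_0=g$. We find that $\Phi_\infty(y)$ is within $C^*$ of $gy$, and that $\|D\Phi_\infty(y)\|\le C^*$. Also $\Phi_\infty(y)\in K$, since $\Phi_t(y)\in K$ for all $t\ge0$. By Proposition~\ref{prop:summary}\eqref{contract},
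\[\|D\rho(g)(y)\|\le C^*e^{-c\,d(1,g)}.\]
This is less than $\frac12$ when $g$ is far enough out. Then $\rho(g^{-1})$ satisfies \ref{C3} at $\lambda$, and the proof is complete.\qed

\end{document}
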